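\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
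\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sep}{Sep}

\title{Unitary groups of free group factors do not have automatic continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the unitary group of a free group factor admits a discontinuous homomorphism to a Polish group. The same holds for every free product of diffuse, Connes embeddable, separable tracial von Neumann algebras, and for every $\mathrm{II}_1$ factor with a finite generating set of free entropy dimension greater than one. The homomorphisms factor through the projective unitary group and are discontinuous even in the norm topology. As an application, automatic continuity also fails for the special unitary group of the reduced $C^*$-algebra of a free group.
\end{abstract}

\section{Introduction}

Let $M$ be a $\mathrm{II}_1$ factor with separable predual. Its unitary group, $\U(M)$, is a Polish group in the strong operator topology, and so is the quotient by the scalars, $\PU(M)$. A Polish group has \emph{automatic continuity} if all of its homomorphisms to separable topological groups are continuous. The closest relatives of $\U(M)$ have this property. Tsankov \cite{Tsa13} proved it for the unitary group of an infinite-dimensional separable Hilbert space, Kittrell and Tsankov \cite{KT10} for full groups of ergodic measure-preserving equivalence relations, and Ben Yaacov, Berenstein and Melleray \cite{BBM13} for the automorphism group of a standard probability space. See \cite{RS24} for a survey.

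For $\mathrm{II}_1$ factors, Dowerk and Thom \cite{DT19} proved that every homomorphism from $\PU(M)$ to a separable group \emph{with a basis of conjugation-invariant identity neighborhoods} is continuous. Their theorem leaves open whether the condition on the target can be removed, that is, whether unitary groups of $\mathrm{II}_1$ factors have automatic continuity. We show that in general they do not.

\begin{mainthm}\label{thmA}
Let $M$ be the free product of two diffuse, Connes embeddable, tracial von Neumann algebras with separable predual, for example the free group factor $L(\F_n)$ with $2\le n\le\infty$. Then neither $\U(M)$ nor $\PU(M)$ has automatic continuity.
\end{mainthm}

To our knowledge these are the first $\mathrm{II}_1$ factors for which automatic continuity is shown to fail. The familiar sources of discontinuity are not available here. The group $\PU(M)$ is simple \cite{dlH79}, and the theorem of Dowerk and Thom rules out compact metrizable and countable discrete targets.

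The only property of free products that we use is that they have many matrix approximations. This is measured by the free entropy dimension $\delta_0(x:M)$ of a self-adjoint tuple $x$ in the presence of $M$, which we recall in Section~\ref{sec:micro}. When $x$ generates $M$ it is Voiculescu's free entropy dimension $\delta_0(x)$.

\begin{mainthm}\label{thmB}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual that contains a self-adjoint tuple $x$ with $\delta_0(x:M)>1$. Then there is a homomorphism from $\PU(M)$ to a Polish group whose lift to $\U(M)$ is discontinuous, even when $\U(M)$ carries the norm topology.
\end{mainthm}

This also applies, for instance, to the group factors of closed orientable surfaces of genus at least two, by the computations in \cite{BDJ08}.

Our homomorphisms come from derivations. Let $\cU$ be the algebra of operators affiliated with $M\bar\otimes M^{\op}$, viewed as an $M$-bimodule. Write $\Tr$ for the trace on $\Mat_n(M\bar\otimes M^{\op})$ with $\Tr(1)=n$.

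\begin{mainthm}\label{thmC}
Let $x=(x_1,\dots,x_n)$ be a self-adjoint tuple in a $\mathrm{II}_1$ factor $M$ with separable predual. There is a projection $e\in\Mat_n(M\bar\otimes M^{\op})$ with $\Tr(e)\ge\delta_0(x:M)$ such that for every $\xi\in e\,\cU^n$ some derivation $D:M\to\cU$ satisfies $D(x_i)=\xi_i$ for all $i$. If $\delta_0(x:M)>1$, then $M$ has a derivation into $\cU$ that is not inner.
\end{mainthm}

Such derivations are the cocycles of the $L^2$-cohomology theory of Connes and Shlyakhtenko \cite{CS05}, in the form given to it by Thom \cite{Tho08}. The work in \cite{CS05}, combined with \cite{BCG03}, gives the corresponding lower bound for derivations defined only on the \emph{algebra} generated by $x$. We need them on all of $M$. Popa and Vaes \cite{PV15}, following work of Thom and of Alekseev and Kyed \cite{AK15}, proved that continuous derivations $M\to\cU$ are inner. So the derivations that we need cannot be found by taking limits, and any that we do find will be discontinuous.

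We give two applications. For a unital $C^*$-subalgebra $\cA\subset M$, let $\SU(\cA)$ be the norm closure of the group generated by the unitaries $e^{ia}$ with $a\in\cA$ self-adjoint and of trace zero. If $\cA$ has a unique trace, this is the closure of the commutator subgroup of the identity component of $\U(\cA)$, so it has no determinant to produce discontinuous characters \cite{HS84}. Chand and Robert \cite{CR23} proved an analogue of the Dowerk--Thom theorem for these groups for a large class of simple $C^*$-algebras.

\begin{maincor}\label{corD}
Let $M$ be as in Theorem~\ref{thmB} and let $\cA\subset M$ be a separable, weakly dense, unital $C^*$-subalgebra, for example $C^*_r(\F_n)\subset L(\F_n)$. Then $\SU(\cA)$, with the norm topology, does not have automatic continuity.
\end{maincor}

\begin{maincor}\label{corE}
Let $M$ be as in Theorem~\ref{thmB}. Then $\PU(M)$ has a discontinuous action by homeomorphisms on the Hilbert cube. It also carries a separable metrizable group topology that is strictly finer than its usual one.
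\end{maincor}

The main step of the proof bounds spaces of matrix approximations in terms of the Jacobian of a system of relations. Bounds of this type appear in \cite{Jun16}, \cite{Shl21} and \cite{HJK24}. We have to control a \emph{projection} of the space of approximate solutions, and for this we prove a form of Sard's theorem whose constants grow only exponentially with the dimension. Its proof uses B\'ezout's theorem and the area formula, in the manner of Yomdin's quantitative Sard theorem \cite{Yom83}.

\tableofcontents

\section{Outline}

A nonzero derivation $d$ of the field $\R$ is discontinuous, and it is a classical observation that $g\mapsto(d(g)g^{-1},g)$ is then a discontinuous homomorphism from $\mathrm{SL}_2(\R)$ to $\mathfrak{sl}_2(\R)\rtimes\mathrm{SL}_2(\R)$. We use the same formula for $\U(M)$, with a derivation $D:M\to\cU$ in place of $d$. The bimodule $\cU$ suits this purpose for two reasons. It is a Polish group in the measure topology. It is also injective as a module over itself, so that a system of linear equations over $\cU$ can be solved as soon as its finite subsystems can.

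To find $D$ with prescribed values $\xi$ on a tuple $x$, it is therefore enough to deal with finitely many further elements $y$ of $M$ and finitely many polynomial relations $F(x,y)=0$ at a time. We must find $\eta$ with
\[
\partial_xF\,\xi+\partial_yF\,\eta=0.
\]
In finite dimensions Sard's theorem suggests that this should be possible. If the solutions of $F=0$ project onto a large set of values of $x$, then over a typical value the tangent space should also have a large projection.

To use this idea we replace $x$ and $y$ by $N\times N$ matrices. The relations then hold only approximately, and the dimension tends to infinity. Moreover, failure of the linearized equation is a condition on the singular values of $\partial_yF$, which is too complicated for a direct use of B\'ezout's theorem. We get around this by recording the failure with a Lagrange multiplier $L$. This replaces the spectral condition by the condition that the polynomial $S=\langle L,F(X,Y)\rangle$, whose degree does not depend on $N$, is almost critical in the variables $(Y,L)$. The pairs $(X,\nabla_XS)$ obtained in this way form an almost Lagrangian set, so they fill at most half of the available dimensions. Each dimension used by the multipliers is thus lost to $X$, and this is incompatible with a large free entropy dimension.

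Section~3 collects definitions and known results. Section~4 proves the finite-dimensional estimate, and Section~5 uses it to prove Theorem~\ref{thmC}. Theorem~\ref{thmB} is proved in Section~6 and Theorem~\ref{thmA} in Section~7. The two corollaries are proved in Section~8, and Section~9 lists some questions.

\section{Background}

Throughout, $M$ is a $\mathrm{II}_1$ factor with separable predual and trace $\tau$. We put $M^e=M\bar\otimes M^{\op}$ and give it the trace $\tau\otimes\tau$. All tuples are finite.

\subsection{Affiliated operators}

Let $\cU$ be the $*$-algebra of closed densely defined operators affiliated with $M^e$. The \textbf{measure topology} on $\cU$ has as a basis of neighborhoods of zero the sets
\[
O(\varepsilon)=\{\xi\in\cU:\ (\tau\otimes\tau)(1_{(\varepsilon,\infty)}(|\xi|))\le\varepsilon\}.
\]
These sets are invariant under multiplication by unitaries, and $O(\varepsilon)+O(\varepsilon')\subset O(\varepsilon+\varepsilon')$. The measure topology makes $\cU$ a complete metrizable topological $*$-algebra in which $M^e$ is dense \cite{Nel74}. On norm-bounded subsets of $M^e$ it agrees with the topology of $\|\cdot\|_2$. Hence $\cU$ is separable, and $(\cU,+)$ is a Polish group.

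Let $T\in\Mat_{r\times s}(M^e)$ have range projection $f$ and kernel projection $e$. Since $|T|$ is invertible on its support in $\Mat_s(\cU)$, the polar decomposition gives
\begin{equation}\label{eq:polar}
T\,\cU^s=f\,\cU^r,\qquad \{\xi\in\cU^s:T\xi=0\}=e\,\cU^s,\qquad \Tr(f)+\Tr(e)=s.
\end{equation}

\begin{theorem}[\cite{Ber82}]\label{thm:injective}
$\cU$ is injective as a left module over itself.
\end{theorem}

We use this in the following standard form.

\begin{lemma}\label{lem:compact}
Consider a system of equations $\sum_w a_{j,w}\zeta_w=b_j$ in unknowns $\zeta_w\in\cU$, where $a_{j,w},b_j\in\cU$ and each sum is finite. If every finite subsystem has a solution, then the whole system has a solution.
\end{lemma}

\begin{proof}
The left side of the $j$th equation is an element $\rho_j$ of the free left $\cU$-module on the unknowns. By finite solvability, $\rho_j\mapsto b_j$ defines a module map from the submodule generated by the $\rho_j$ to $\cU$. By Theorem~\ref{thm:injective} it extends to the free module. The values of the extension on the basis solve the system.
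\end{proof}

\subsection{Derivations}

We make $\cU$ an $M$-bimodule by $v\cdot\xi\cdot w=(v\otimes w^{\op})\xi$. A \textbf{derivation} is a $\C$-linear map $D:M\to\cU$ with $D(vw)=v\cdot D(w)+D(v)\cdot w$. It is \textbf{inner} if there is $\zeta\in\cU$ with $D(w)=w\cdot\zeta-\zeta\cdot w$ for all $w$.

\begin{theorem}[\cite{PV15}]\label{thm:PV}
A derivation $M\to\cU$ that is continuous from the norm topology to the measure topology is inner.
\end{theorem}

Let $P$ be a noncommutative polynomial in self-adjoint variables $T_1,\dots,T_s$, and let $w$ be a self-adjoint $s$-tuple in $M$ or in a matrix algebra. For a monomial $P$, the \textbf{free difference quotient} is
\[
\partial_iP(w)=\sum_{P=P_1T_iP_2}P_1(w)\otimes P_2(w)^{\op},
\]
and we extend this linearly in $P$. If $w\in M^s$ and $\xi\in\cU^s$, the map $\Delta(P)=\sum_i\partial_iP(w)\xi_i$ is linear and satisfies
\begin{equation}\label{eq:leibniz}
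\Delta(PQ)=P(w)\cdot\Delta(Q)+\Delta(P)\cdot Q(w).
\end{equation}
For a tuple $W$ of matrices, let $U\otimes V^{\op}$ act on matrices by $H\mapsto UHV$. Then $\partial_iP(W)$ is the derivative of the map $W\mapsto P(W)$ in its $i$th variable.

\subsection{Microstates and free entropy dimension}\label{sec:micro}

Let $\tr$ be the normalized trace on $\Mat_N(\C)$. We view $(\Mat_N^{\sa})^s$ as a Euclidean space of dimension $sN^2$, with $|W|^2=\sum_i\tr(W_i^2)$. A subset of a Euclidean space is \textbf{$t$-separated} if distinct points of it are at distance at least $t$. We write $\Sep_t(\Gamma)$ for the supremum of the cardinalities of the $t$-separated subsets of $\Gamma$.

\begin{definition}
Let $w$ be a self-adjoint $s$-tuple in $M$. A \textbf{$(k,\gamma)$-microstate} for $w$ is a tuple $W\in(\Mat_N^{\sa})^s$ with $\|W_i\|\le\|w_i\|+1$ for all $i$ and $|\tr P(W)-\tau(P(w))|<\gamma$ for all monomials $P$ of degree at most $k$.

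For self-adjoint tuples $x$ and $y$, let $\Gamma_N(x:y;k,\gamma)$ be the set of all $X$ for which some pair $(X,Y)$ is a $(k,\gamma)$-microstate of size $N$ for $(x,y)$. Put
\[
\delta_0(x:y)=\limsup_{t\to0}\ \inf_{k,\gamma}\ \limsup_{N\to\infty}\ \frac{\log\Sep_t\big(\Gamma_N(x:y;k,\gamma)\big)}{N^2\log(1/t)}
\]
and $\delta_0(x:M)=\inf_y\delta_0(x:y)$, where $y$ ranges over all self-adjoint tuples in $M$.
\end{definition}

For empty $y$ this is Jung's formula \cite{Jun03} for Voiculescu's free entropy dimension $\delta_0(x)$ \cite{Voi96}. The particular bound on the operator norms does not matter, since truncating a good microstate by functional calculus moves it very little. The next lemma is also standard, compare \cite{Voi96}.

\begin{lemma}\label{lem:extend}
Let $\mathcal Z$ be a set of self-adjoint elements that generates $M$ together with $x$. For all $y,k,\gamma$ there are a tuple $z$ from $\mathcal Z$ and $k',\gamma'$ such that $\Gamma_N(x:z;k',\gamma')\subset\Gamma_N(x:y;k,\gamma)$ for all $N$. In particular, if $x$ generates $M$ then $\delta_0(x:M)=\delta_0(x)$.
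\end{lemma}

\begin{proof}
By the Kaplansky density theorem there are a tuple $z$ from $\mathcal Z$ and self-adjoint polynomials $q_j$ such that the elements $y_j'=q_j(x,z)$ satisfy $\|y'_j\|\le\|y_j\|$, and the moments of $(x,y')$ of degree at most $k$ are within $\gamma/2$ of those of $(x,y)$. Let $f_j$ be the truncation of $\R$ onto $[-\|y_j\|,\|y_j\|]$. For a microstate $(X,Z)$ of $(x,z)$ put $Y_j=f_j(q_j(X,Z))$. The norms of the $q_j(X,Z)$ are uniformly bounded, $f_j$ is a uniform limit of polynomials on bounded intervals, and $f_j(y_j')=y_j'$. So the moments of $(X,Y)$ tend to those of $(x,y')$ as $k'\to\infty$ and $\gamma'\to0$, uniformly in $N$. For the last claim take $\mathcal Z$ to be empty.
\end{proof}

\section{Counting almost critical points}

Let $S(x,z)$ be a function on $\R^a\times\R^b$. Under a nondegeneracy condition, the points $(x,\nabla_xS)$ with $\nabla_zS=0$ form an immersed Lagrangian submanifold of $\R^{2a}$, which has dimension $a$. This is the classical construction by generating functions. We need a version for polynomials with no nondegeneracy condition, with the equation replaced by an inequality, and with control of the constants.

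\begin{proposition}\label{prop:sard}
Let $S$ be a real polynomial of degree at most $d$ on $\R^a\times\R^b$, where $d\ge1$. For $R\ge1$ and $0<t\le1$ let
\[
\Lambda=\big\{(x,\nabla_xS(x,z)):\ |x|^2+|z|^2+|\nabla_xS(x,z)|^2\le R^2,\ \ |\nabla_zS(x,z)|\le t^2\big\}.
\]
Then $\Sep_t(\Lambda)\le C^{a+b}\,t^{-a}$, where $C=2^8(2d)^3(R+2)^2$.
\end{proposition}

The bound does not involve the coefficients of $S$. The symplectic structure enters through the following lemma. Write $\omega((x,\mu),(x',\mu'))=\langle x,\mu'\rangle-\langle x',\mu\rangle$ for the standard symplectic form on $\R^{2a}$.

\begin{lemma}\label{lem:isotropic}
Let $E$ be a Euclidean space of dimension $2a$ and let $T:E\to\R^{2a}$ be linear with $|\omega(Tu,Tw)|\le t^2|u||w|$ for all $u,w\in E$. Then $|Tu|\le t|u|$ on a subspace of dimension at least $a$.
\end{lemma}

\begin{proof}
Otherwise more than $a$ singular values of $T$ exceed $t$. So there is a subspace $E'$ of dimension greater than $a$ such that $|Tu|>t|u|$ for all nonzero $u\in E'$. Let $J$ be the standard complex structure on $\R^{2a}$. The subspaces $TE'$ and $JTE'$ have dimension greater than $a$, so there are nonzero $u,w\in E'$ with $Tw=JTu$. Then $|\omega(Tu,Tw)|=|Tu||Tw|>t^2|u||w|$, a contradiction.
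\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sard}]
Take a $t$-separated subset of $\Lambda$ with $K$ points, and let $\Omega$ be the union of the open balls of radius $t/2$ about them. If $v$ is the volume of the unit ball of $\R^{2a}$, then $\vol(\Omega)=Kv(t/2)^{2a}$. We will cover $\Omega$ by the projection of an algebraic manifold, and then bound both the Jacobian of the projection and the volume of the manifold.

Write $\zeta=(x,z)$ and $G(\zeta)=(x,\nabla_xS(\zeta))$. For $p\in\R^{2a}$ put
\[
\Psi(p,\zeta)=\Big(x,\ z,\ \nabla_xS(\zeta),\ \frac{\nabla_zS(\zeta)}{t^2},\ \frac{p-G(\zeta)}{t}\Big)\in\R^{4a+2b},
\qquad \Phi=|\Psi|^2.
\]
The map $\Psi$ is a polynomial immersion of degree at most $d$. By Sard's theorem, the map $\nabla_\zeta\Phi:\R^{3a+b}\to\R^{a+b}$ has a regular value $\beta$ with $|\beta|\le1$. Its preimage $V$ is a smooth manifold of dimension $2a$. Give $V$ the Riemannian metric pulled back by $\Psi$, and let $V_0$ be the part of $V$ on which $|\Psi|\le R+2$.

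\medskip
\noindent\emph{Step 1: the projection $(p,\zeta)\mapsto p$ maps $V_0$ onto a set containing $\Omega$.}
Let $p\in\Omega$. There is $\zeta_0$ with $|\zeta_0|\le R$ and $\Phi(p,\zeta_0)\le R^2+5/4$. Since $\Phi\ge|\zeta|^2$, the function $\zeta\mapsto\Phi(p,\zeta)-\langle\beta,\zeta\rangle$ attains its minimum at some $\zeta_1$, and $(p,\zeta_1)\in V$. The number $s=|\Psi(p,\zeta_1)|$ is at least $|\zeta_1|$, so $s^2-s\le R^2+R+5/4$. Hence $s\le R+2$.

\medskip
\noindent\emph{Step 2: the Jacobian of this projection is at most $(4t)^a$ on $V$.}
For a tangent vector $u$ to $V$, let $\dot x,\dot z,\dot\mu,\dot\nu,\dot G,\dot p$ be the derivatives of $x,z,\nabla_xS,\nabla_zS,G,p$ along $u$. The length of $u$ is given by
\[
|u|^2=|\dot G|^2+|\dot z|^2+t^{-4}|\dot\nu|^2+t^{-2}|\dot p-\dot G|^2.
\]
For two tangent vectors $u_1,u_2$ at the same point, symmetry of the Hessian of $S$ says that
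\[
\langle\dot\mu_1,\dot x_2\rangle+\langle\dot\nu_1,\dot z_2\rangle=\langle\dot\mu_2,\dot x_1\rangle+\langle\dot\nu_2,\dot z_1\rangle .
\]
By the Cauchy--Schwarz inequality it follows that
\[
|\omega(\dot G_1,\dot G_2)|=|\langle\dot\nu_1,\dot z_2\rangle-\langle\dot\nu_2,\dot z_1\rangle|\le t^2|u_1||u_2|.
\]
Lemma~\ref{lem:isotropic} gives a subspace of dimension at least $a$ on which $|\dot G|\le t|u|$. Since $|\dot p|\le|\dot G|+t|u|$, the map $u\mapsto\dot p$ has norm at most $2t$ on this subspace and at most $2$ on the whole tangent space. The product of its singular values is therefore at most $(2t)^a2^a$.

\medskip
\noindent\emph{Step 3: $\vol(V_0)\le2^{4a+2b}(2d)^{3a+b}(R+2)^{2a}v$.}
For a set $I$ of $2a$ of the coordinates of $\R^{4a+2b}$, let $\Psi_I:V\to\R^{2a}$ be the corresponding part of $\Psi$. The Cauchy--Binet formula gives $\sum_I|\Jac\Psi_I|^2=1$, so $\sum_I|\Jac\Psi_I|\ge1$. There are at most $2^{4a+2b}$ sets $I$.

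Fix $I$ and $w\in\R^{2a}$. A point of $V$ at which $\Psi_I=w$ and $\Jac\Psi_I\ne0$ is a nondegenerate solution of the system $\nabla_\zeta\Phi=\beta$, $\Psi_I=w$. This system consists of $3a+b$ polynomial equations of degree at most $2d$ in $3a+b$ unknowns. By B\'ezout's theorem it has at most $(2d)^{3a+b}$ nondegenerate solutions. Since $\Psi_I(V_0)$ lies in the ball of radius $R+2$, the area formula gives
\[
\int_{V_0}|\Jac\Psi_I|\le(2d)^{3a+b}(R+2)^{2a}v .
\]
Summing over $I$ proves the claim.

\medskip
By Steps 1 and 2 and the area formula, $Kv(t/2)^{2a}\le(4t)^a\vol(V_0)$. Step 3 now yields
\[
K\le2^{8a+2b}(2d)^{3a+b}(R+2)^{2a}\,t^{-a}\le C^{a+b}t^{-a}.\qedhere
\]
\end{proof}

\section{Constructing derivations}

In this section we prove Theorem~\ref{thmC}. Fix a self-adjoint tuple $x=(x_1,\dots,x_n)$ in $M$.

\subsection{Finitely many relations}

A \textbf{system of relations} is a pair $\sigma=(y,F)$, where $y$ is a self-adjoint $m$-tuple in $M$ and $F=(F_1,\dots,F_r)$ is a tuple of self-adjoint polynomials with $F(x,y)=0$. Its Jacobian has two blocks,
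\[
B=\partial_xF(x,y)\in\Mat_{r\times n}(M^e),\qquad A=\partial_yF(x,y)\in\Mat_{r\times m}(M^e).
\]
We say that $\xi\in\cU^n$ is \textbf{admissible} for $\sigma$ if $B\xi+A\eta=0$ for some $\eta\in\cU^m$.

Let $q\in\Mat_r(M^e)$ be the kernel projection of $A^*$, and let $e_\sigma\in\Mat_n(M^e)$ be the kernel projection of $qB$. By \eqref{eq:polar} we have $A\,\cU^m=(1-q)\,\cU^r$. So $\xi$ is admissible exactly when $qB\xi=0$, and the admissible vectors form the set $e_\sigma\,\cU^n$.

\begin{proposition}\label{prop:rank}
For every system of relations $\sigma=(y,F)$ we have $\Tr(e_\sigma)\ge\delta_0(x:y)$.
\end{proposition}

\begin{proof}
Let $\kappa=n-\Tr(e_\sigma)$. By \eqref{eq:polar} this is the trace of the support of $qBB^*q$. Fix $\theta>0$, and choose $0<c\le1$ so that the spectral projection $g$ of $qBB^*q$ for the interval $(c^2,\infty)$ has trace at least $\kappa-\theta$. Note that $g\le q$.

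Now fix $0<t<c$, put $\varepsilon=t^2/2$, and consider the self-adjoint operator
\[
Q=c^{-2}BB^*-\varepsilon^{-2}AA^*-1\in\Mat_r(M^e).
\]
Every nonzero vector $\lambda$ in the range of $g$ satisfies $A^*\lambda=0$ and $\|B^*\lambda\|>c\|\lambda\|$, so $\langle Q\lambda,\lambda\rangle>0$. Thus $g\wedge1_{(-\infty,0]}(Q)=0$, and therefore
\begin{equation}\label{eq:positive}
\Tr(1_{(0,\infty)}(Q))\ge\Tr(g)\ge\kappa-\theta .
\end{equation}

We transfer this to matrices. For a microstate $(X,Y)$ of size $N$, regard $F$ as a map $(\Mat_N^{\sa})^{n+m}\to(\Mat_N^{\sa})^r$. Let $B_N$ and $A_N$ be its derivatives at $(X,Y)$ in the variables $X$ and $Y$, and put
\[
Q_N=c^{-2}B_NB_N^*-\varepsilon^{-2}A_NA_N^*-1 .
\]
The complexifications of $B_N$ and $A_N$ are $\partial_xF(X,Y)$ and $\partial_yF(X,Y)$. The operator $H\mapsto UHV$ on $\Mat_N(\C)$ has trace $N^2\tr(U)\tr(V)$. Hence, for each $j$, the trace of $Q_N^j$ divided by $N^2$ is a fixed polynomial in the moments of $(X,Y)$, and the same polynomial in the moments of $(x,y)$ equals $\Tr(Q^j)$. The norms of the $Q_N$ are bounded independently of $N$ and of the microstate. So the normalized eigenvalue distribution of $Q_N$ converges weakly to the spectral distribution of $Q$ as $k\to\infty$ and $\gamma\to0$, uniformly in $N$. The interval $(0,\infty)$ is open and $F(x,y)=0$. By \eqref{eq:positive} we can therefore choose $k$ and $\gamma$ so that every $(k,\gamma)$-microstate $(X,Y)$, of any size $N$, satisfies:
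\begin{enumerate}[(i)]
\item $|F(X,Y)|\le\varepsilon$, and
\item the span $E$ of the eigenvectors of $Q_N$ with positive eigenvalue has dimension at least $(\kappa-2\theta)N^2$.
\end{enumerate}
For $L\in E$ we have
\begin{equation}\label{eq:multiplier}
|B_N^*L|^2\ge c^2\big(|L|^2+\varepsilon^{-2}|A_N^*L|^2\big).
\end{equation}
In particular $B_N^*$ is injective on $E$.

Next we apply Proposition~\ref{prop:sard} to the real polynomial
\[
S(X,Y,L)=\sum_{j=1}^r\tr\big(L_jF_j(X,Y)\big),\qquad L\in(\Mat_N^{\sa})^r,
\]
with $X$ as the first variable and $(Y,L)$ as the second. Here $a=nN^2$ and $b=(m+r)N^2$, and we may take $d=1+\max_j\deg F_j$. We use
\[
R^2=2+\sum_i(\|x_i\|+1)^2+\sum_j(\|y_j\|+1)^2 .
\]
The resulting constant $C$ does not depend on $N$ or $t$. The gradients of $S$ are
\[
\nabla_XS=B_N^*L,\qquad\nabla_YS=A_N^*L,\qquad\nabla_LS=F(X,Y).
\]

Let $X\in\Gamma_N(x:y;k,\gamma)$, and choose $Y$ so that $(X,Y)$ is a $(k,\gamma)$-microstate. Let $\mu=B_N^*L$ with $L\in E$ and $|\mu|\le c$. By \eqref{eq:multiplier} we have $|L|\le1$ and $|A_N^*L|\le\varepsilon$. Together with (i), this shows that $(X,\mu)$ belongs to the set $\Lambda$ of Proposition~\ref{prop:sard}. Thus the fiber of $\Lambda$ over $X$ contains a ball of radius $c$ in a subspace of dimension at least $(\kappa-2\theta)N^2$. By comparing volumes, that ball contains a $t$-separated set with at least $(c/t)^{(\kappa-2\theta)N^2}$ points. Letting $X$ run over a $t$-separated set, we obtain
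\[
\Sep_t\big(\Gamma_N(x:y;k,\gamma)\big)\cdot(c/t)^{(\kappa-2\theta)N^2}\le\Sep_t(\Lambda)\le C^{(n+m+r)N^2}t^{-nN^2}.
\]
Take logarithms, divide by $N^2\log(1/t)$, and let $N\to\infty$ and then $t\to0$. Since $c$ and $C$ do not depend on $t$, we get $\delta_0(x:y)\le n-\kappa+2\theta$. Finally let $\theta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

Any two systems of relations $\sigma$ and $\sigma'$ can be concatenated to a system $\sigma''$. A vector that is admissible for $\sigma''$ is admissible for both, so $e_{\sigma''}\le e_\sigma\wedge e_{\sigma'}$. The projections $e_\sigma$ thus form a downward directed family. Let $e$ be their infimum. Normality of the trace and Proposition~\ref{prop:rank} give $\Tr(e)\ge\delta_0(x:M)$.

Let $\xi\in e\,\cU^n$, so that $\xi$ is admissible for every system of relations. A derivation $D$ with $D(x_i)=\xi_i$ is the same thing as a solution of the following equations in unknowns $D_w\in\cU$, indexed by $w\in M$:
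\begin{equation}\label{eq:system}
D_{\alpha v+w}=\alpha D_v+D_w,\qquad D_{vw}=(v\otimes1)D_w+(1\otimes w^{\op})D_v,\qquad D_{x_i}=\xi_i .
\end{equation}
Here $v,w\in M$, $\alpha\in\C$ and $1\le i\le n$. By Lemma~\ref{lem:compact} it suffices to solve a finite subsystem.

Let $W\subset M$ be the finite set of indices that occur in such a subsystem, and let $y$ list the real and imaginary parts of the elements of $W$. For each $w\in W$ choose a linear polynomial $P_w$ with $P_w(x,y)=w$. Let $T_1,\dots,T_n$ be the variables corresponding to $x$. Each equation of the subsystem determines a polynomial that vanishes at $(x,y)$, namely
\[
P_{\alpha v+w}-\alpha P_v-P_w,\qquad P_{vw}-P_vP_w,\qquad\text{or}\qquad P_{x_i}-T_i .
\]
Let $F$ list the real and imaginary parts of these polynomials. Then $(y,F)$ is a system of relations, so there is $\eta$ with $B\xi+A\eta=0$. This means that the map
\[
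\Delta(P)=\partial_xP(x,y)\,\xi+\partial_yP(x,y)\,\eta
\]
vanishes on the entries of $F$, and hence on the polynomials listed above. By \eqref{eq:leibniz}, the elements $D_w=\Delta(P_w)$ solve the subsystem. This proves the first assertion.

Now suppose that $\delta_0(x:M)>1$. Let $T\in\Mat_{n\times1}(M^e)$ be the column with entries $x_i\otimes1-1\otimes x_i^{\op}$, and let $f$ be its range projection. Every inner derivation $D$ satisfies $(D(x_i))_i\in T\,\cU=f\,\cU^n$. Since $\Tr(f)\le1<\Tr(e)$, we have $fe\ne e$. So some column $\xi$ of $e$ does not lie in $f\,\cU^n$, and a derivation with these values on $x$ is not inner. \qed

\section{Discontinuous homomorphisms}

The group $\U(M)$ acts on $(\cU,+)$ by $\xi\mapsto u\cdot\xi\cdot u^*$, and the scalars act trivially. The map $u\mapsto u\otimes(u^*)^{\op}$ is continuous from the strong topology to the measure topology, and multiplication in $\cU$ is jointly continuous. So the induced action of $\PU(M)$ is continuous, and
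\[
H=\cU\rtimes\PU(M)
\]
is a Polish group in the product topology.

\begin{lemma}\label{lem:cocycle}
Let $D:M\to\cU$ be a derivation and put $c(u)=D(u)\cdot u^*$ for $u\in\U(M)$. Then $\pi_D([u])=(c(u),[u])$ defines a homomorphism $\pi_D:\PU(M)\to H$.
\end{lemma}

\begin{proof}
Since $D$ is $\C$-linear, $c(\lambda u)=c(u)$ for every scalar $\lambda$ of modulus one. The Leibniz rule gives
\[
c(uv)=\big(D(u)\cdot v+u\cdot D(v)\big)\cdot v^*u^*=c(u)+u\cdot c(v)\cdot u^* .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:continuity}
Let $\cA\subset M$ be a unital $C^*$-subalgebra. If the restriction of $c$ to $\U(\cA)$ is continuous at $1$ for the norm topology, then the restriction of $D$ to $\cA$ is continuous for the norm topology.
\end{lemma}

\begin{proof}
By linearity it is enough to show that $D(a_j)\to0$ whenever the $a_j\in\cA$ are self-adjoint contractions with $\|a_j\|\to0$. The unitaries $u_j=(1-a_j^2)^{1/2}+ia_j$ lie in $\cA$ and tend to $1$ in norm. Since $c(1)=0$, both $c(u_j)$ and $c(u_j^*)$ tend to $0$. For a unitary $u$ we have $D(u)=(1\otimes u^{\op})c(u)$, and the sets $O(\varepsilon)$ are invariant under multiplication by unitaries. Therefore
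\[
D(a_j)=\tfrac1{2i}\big(D(u_j)-D(u_j^*)\big)\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Theorem~\ref{thmC} there is a derivation $D:M\to\cU$ that is not inner. By Theorem~\ref{thm:PV} it is not continuous for the norm topology. Lemma~\ref{lem:continuity} with $\cA=M$ shows that $c$ is not continuous for the norm topology either. So the homomorphism $u\mapsto\pi_D([u])$ from $\U(M)$ to $H$ is discontinuous for the norm topology.
\end{proof}

The strong topology is coarser than the norm topology, and the quotient map $\U(M)\to\PU(M)$ is continuous. Hence $\pi_D$ and its lift are also discontinuous for the Polish topologies of $\PU(M)$ and $\U(M)$.

\section{Free products}

We now check that free products satisfy the hypothesis of Theorem~\ref{thmB}. The estimate is a routine consequence of Voiculescu's random matrix model. We include the proof because we need it in the presence of the whole algebra.

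Recall that a tracial von Neumann algebra is \textbf{Connes embeddable} if every self-adjoint tuple in it is the limit in moments, as $N\to\infty$, of tuples of $N\times N$ matrices with the same bounds on their norms.

\begin{theorem}[\cite{Voi91}, \cite{Voi98}]\label{thm:free}
For $1\le i\le l$ let $W^i_N$ be a tuple of self-adjoint $N\times N$ matrices, with norms bounded independently of $N$, that converges in moments to a tuple $w^i$. Let $V_1,\dots,V_l$ be independent Haar distributed unitary matrices. Then the joint moments of the tuples $V_iW^i_NV_i^*$ converge in probability to those of freely independent copies of $w^1,\dots,w^l$.
\end{theorem}

Let $M=M_1*M_2*\cdots$ be the free product of finitely or countably many, and at least two, diffuse Connes embeddable algebras with separable predual. Then $M$ is a $\mathrm{II}_1$ factor \cite{Pop83}. Since $M_i$ is diffuse, it contains a self-adjoint element $s_i$ with the standard semicircular distribution.

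\begin{proposition}\label{prop:freeproduct}
If $n$ is finite and at most the number of free factors, then $\delta_0(s_1,\dots,s_n:M)\ge n$.
\end{proposition}

\begin{proof}
Write $x=(s_1,\dots,s_n)$, and let $X=(X_1,\dots,X_n)$ consist of independent GUE matrices, normalized so that the expectation of $\tr(X_i^2)$ is $1$. We claim that, for all $y,k,\gamma$, the probability that $X\in\Gamma_N(x:y;k,\gamma)$ tends to $1$ as $N\to\infty$.

By Lemma~\ref{lem:extend} we may assume that $y=(z^1,\dots,z^l)$, where $l\ge n$ and $z^i$ is a tuple in $M_i$. For $i\le l$ choose matrices $(S^i_N,Z^i_N)$ that converge in moments to $(s_i,z^i)$ and have the same norm bounds. After conjugating, we may assume that $S_N^i$ is diagonal with increasing entries.

For $i\le n$ we can realize $X_i$ as $V_iE_iV_i^*$, where $E_i$ is the diagonal matrix of eigenvalues in increasing order, $V_i$ is Haar distributed, and all the $V_i$ and $E_i$ are independent. For $n<i\le l$ take further independent Haar unitaries $V_i$. By Wigner's theorem and the convergence of the extreme eigenvalues \cite{AGZ10}, $|E_i-S^i_N|\to0$ in probability, and $\|X_i\|\le3$ with probability tending to $1$. Theorem~\ref{thm:free} now shows that
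\[
(X_1,\dots,X_n,\ V_1Z^1_NV_1^*,\dots,V_lZ^l_NV_l^*)
\]
is a $(k,\gamma)$-microstate for $(x,y)$ with probability tending to $1$. This proves the claim.

Put $a=nN^2$. In an orthonormal basis, the $a$ coordinates of $X$ are independent Gaussians of variance $N^{-2}$. So the density of $X$ is at most $(N^2/2\pi)^{a/2}$. A ball of radius $t$ has volume at most $(2\pi e/a)^{a/2}t^a$, and hence probability at most $(2t)^a$. The balls of radius $t$ about a maximal $t$-separated subset cover $\Gamma_N(x:y;k,\gamma)$. It follows that
\[
\Sep_t\big(\Gamma_N(x:y;k,\gamma)\big)\ge\tfrac12(2t)^{-nN^2}
\]
for all large $N$, and so $\delta_0(x:y)\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Proposition~\ref{prop:freeproduct} gives $\delta_0(s_1,s_2:M)\ge2$, so Theorem~\ref{thmB} applies. The free group factors are examples because $L(\F_n)=L(\mathbb Z)*L(\F_{n-1})$, and both free factors are diffuse and Connes embeddable.
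\end{proof}

\begin{remark}
For infinite free products, such as $L(\F_\infty)$, the discontinuity can be seen without Theorem~\ref{thm:PV}. By Proposition~\ref{prop:freeproduct}, the projection of Theorem~\ref{thmC} for the tuple $(s_1,\dots,s_n)$ is the identity, for every $n$. Applying Lemma~\ref{lem:compact} to the equations \eqref{eq:system}, we can therefore prescribe $D(s_i)$ for all $i$ at once. If we take $D(s_i)$ to be $i$ times the identity, then $s_i/i\to0$ in norm while $D(s_i/i)=1$.
\end{remark}

\section{Applications}

\subsection{Special unitary groups of $C^*$-algebras}

The discontinuity of a derivation is already visible on any weakly dense $C^*$-subalgebra. This follows from the noncommutative Lusin theorem.

\begin{theorem}[\cite{Tak79}, Theorem II.4.15]\label{thm:lusin}
Let $\cA\subset M$ be a weakly dense unital $C^*$-subalgebra, let $w\in M$, and let $\varepsilon>0$. There are $a\in\cA$ with $\|a\|\le2\|w\|$ and a projection $p\in M$ with $\tau(p)<\varepsilon$ such that $(w-a)(1-p)=0$.
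\end{theorem}

\begin{lemma}\label{lem:dense}
Let $\cA\subset M$ be a weakly dense unital $C^*$-subalgebra. If a derivation $D:M\to\cU$ is norm continuous on $\cA$, then it is norm continuous on $M$.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose $\rho>0$ so that $D(a)\in O(\varepsilon)$ for all $a\in\cA$ with $\|a\|\le2\rho$. Let $w\in M$ with $\|w\|\le\rho$, take $a$ and $p$ from Theorem~\ref{thm:lusin}, and put $v=w-a$. Since $v=vp$, we have
\[
D(v)=(v\otimes1)D(p)+(1\otimes p^{\op})D(v).
\]
The range projections of $v\otimes1$ and $1\otimes p^{\op}$ have trace less than $\varepsilon$, so both terms on the right lie in $O(\varepsilon)$. Hence $D(w)=D(a)+D(v)\in O(3\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
Let $D$ be a derivation that is not inner. By Theorem~\ref{thm:PV} and Lemmas~\ref{lem:dense} and~\ref{lem:continuity}, there are $u_j\in\U(\cA)$ with $\|u_j-1\|\to0$ such that $c(u_j)$ does not tend to $0$. For large $j$ write $u_j=e^{ia_j}$, with $a_j\in\cA$ self-adjoint and $\|a_j\|\to0$. The unitaries $u_j'=e^{i(a_j-\tau(a_j))}$ lie in $\SU(\cA)$ and tend to $1$ in norm. They are scalar multiples of the $u_j$, so $c(u_j')=c(u_j)$. Thus $u\mapsto\pi_D([u])$ is discontinuous on $\SU(\cA)$.
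\end{proof}

\subsection{Actions and topologies}

\begin{proof}[Proof of Corollary~\ref{corE}]
Let $\pi_D:\PU(M)\to H$ be discontinuous. Every Polish group embeds as a topological subgroup in the homeomorphism group of the Hilbert cube \cite{Usp86}. Composing $\pi_D$ with such an embedding of $H$ gives a discontinuous action.

The map $\pi_D$ is injective, so the topology of $H$ pulls back to a separable metrizable group topology on $\PU(M)$. This topology contains the usual one, because the projection $H\to\PU(M)$ is continuous. The two are different because $\pi_D$ is discontinuous.
\end{proof}

\section{Other targets and other factors}

Our construction depends on the target $H$, whose normal subgroup $\cU$ is not locally convex. We do not know whether the discontinuity can be detected by a more classical target.

\begin{question}
Is every unitary representation of $\U(L(\F_2))$ on a separable Hilbert space continuous?
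\end{question}

Connes embeddability is used only to produce microstates. Neither it nor any other form of matrix approximation appears in the conclusion of Theorem~\ref{thmA}.

\begin{question}
Does automatic continuity fail for the unitary group of every free product of two diffuse tracial von Neumann algebras with separable predual? Does it fail for some $\mathrm{II}_1$ factor with property (T)?
\end{question}

\end{document}
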